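\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\gerp}{\mathfrak{p}}
\newcommand{\gern}{\mathfrak{n}}
\newcommand{\gera}{\mathfrak{a}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}

\begin{document}

\title{Lehmer's Problem over Fields of Torsion Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
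\maketitle

\section{Introduction}

\noindent This paper gives a lower bound for the height of an algebraic number in terms of its degree over the field generated by all the torsion points of an elliptic curve. Two lines of work lead to this question. One is Lehmer's problem and its relative form over abelian extensions. The other is the study of infinite non-abelian extensions of $\QQ$ that contain no elements of small height. We review both before stating the result.

\medskip

\noindent Let $h$ be the absolute logarithmic Weil height, and let $\alpha$ be a non-zero algebraic number that is not a root of unity. Lehmer \cite{Lehmer} asked whether $h(\alpha)\geq c/[\QQ(\alpha):\QQ]$ with an absolute constant $c>0$. Dobrowolski \cite{Dob} proved this up to a power of the logarithm of the degree. His proof compares $\alpha^p$ with the conjugates of $\alpha$ modulo $p$, for a number of primes $p$ that grows with the degree.

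It turned out later that the abelian part of the degree plays no role. Amoroso and Dvornicich \cite{AD} showed that $h(\alpha)$ is bounded away from zero for $\alpha\in\QQ^{\ab}$. Amoroso and Zannier \cite{AZ} then proved, for every number field $K$, that
\[
h(\alpha)\geq \frac{c(K)}{D}\left(\frac{\log\log 5D}{\log 2D}\right)^{13},\qquad D=[K^{\ab}(\alpha):K^{\ab}].
\]
This covers the field generated by the torsion points of $\Gm$, or of an elliptic curve with complex multiplication. It is essential to the method that a Frobenius element in an abelian extension does not depend on the place chosen above the prime.

\medskip

\noindent The second line of work starts with a theorem of Habegger. Following Bombieri and Zannier \cite{BZ}, one says that a field of algebraic numbers has property (B) if the non-zero heights of its elements are bounded away from zero. Habegger \cite{Hab} proved that $\QQ(E_\tors)$ has property (B) for every elliptic curve $E/\QQ$. When $E$ has no complex multiplication this field is very far from abelian, and the argument relies on a prime of supersingular reduction, supplied by Elkies \cite{Elk87}, at which the square of Frobenius is a scalar. Frey \cite{Frey} made the bound explicit. Amoroso and Terracini \cite{AT} extended the theorem, under additional hypotheses, to modular forms with a vanishing Hecke eigenvalue, and Conti and Terracini \cite{CT} treated other Galois representations by means of Sen's work on ramification.

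These results bound the height inside the field. They do not formally imply anything about numbers of degree $D>1$ over it, since property (B) can be lost in a quadratic extension \cite{ADZ}. One is therefore led to ask whether Habegger's theorem is the case $D=1$ of a bound with Lehmer's exponent, as the theorem of Amoroso and Dvornicich is. We show that it is. For a prime $p$, write $D_p$ for the largest power of $p$ that divides $D$.

\medskip

\noindent {\bf Theorem~\ref{thm:torsion}.} \emph{Let $A$ be an abelian variety over a number field $K$ and let $L=K^{\ab}(A_\tors)$. Let $\alpha\in\Qbar^\times$ be not a root of unity and put $D=[L(\alpha):L]$.
\begin{enumerate}
\item If $A$ is an elliptic curve and $K$ has a real place, then for every $\varepsilon>0$
\[ h(\alpha)\geq c\,D^{-1-\varepsilon},\qquad c=c(A,K,\varepsilon)>0. \]
The same holds for every $A$ with infinitely many primes of supersingular reduction.
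\item If $A$ has potentially supersingular reduction at one prime above $p$, then
\[ h(\alpha)\geq \frac{\exp(-C\sqrt{\log 2D})}{D\cdot D_p},\qquad C=C(A,K,p). \]
The factor $D_p$ may be omitted if $\alpha^{-1}$ is conjugate to $\alpha$ over $L$.
\end{enumerate}}

\medskip

\noindent Part (1) applies to every elliptic curve over $\QQ$. The numbers $2^{1/n}$ show that the exponent $1$ cannot be lowered, and removing $\varepsilon$ would answer Lehmer's original question. Part (2) has an analogue for every newform with $a_p=0$ at one prime $p$ not dividing the level (Corollary~\ref{cor:modular}). We have not been able to remove the factor $D_p$ when only one supersingular prime is available, and we prove nothing when there is none.

Dobrowolski's method cannot be carried over directly, because far too few supersingular primes are known to exist. We work at one fixed prime instead. In \S\ref{sec:orbits} we isolate the properties of that prime which we need, and in \S\ref{sec:ss} we verify them for supersingular primes using $p$-adic Hodge theory. The main tool, developed in \S\ref{sec:cong}, is that a congruence between two finite sets of algebraic numbers becomes deeper each time both sets are raised to the $p$-th power, while the total depth of such congruences is limited by the height. The use of such growing congruences to reach exponent one from a single prime is due to Mello \cite{Mello}, who applied them to the N\'eron--Tate height. As in Cantor and Straus \cite{CS}, a Vandermonde determinant takes the place of an auxiliary polynomial.

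Two further difficulties come from the wild ramification of $L$ at $p$. First, when the minimal polynomial of $\alpha$ over $L$ is highly ramified, Frobenius must be replaced by inertia, and the inertia group varies with the place above $p$. For $D=1$ one element of inertia suffices. We need about $\log D$ of them at once, and at a proportion of the places that does not tend to zero with $1/D$. This is arranged in \S\ref{sec:ram}. Second, inertia may only multiply the conjugates of $\alpha$ by roots of unity, in which case the congruences carry no information. Habegger removes such roots of unity by passing to a number of the form $\sigma(\alpha)/\alpha^g$, but for $D>1$ this can square the degree. In \S\ref{sec:main} we apply his device to the norm of $\alpha$ alone. This reduces us to roots of unity of order dividing $D$, and only their $p$-part matters.

\section{Galois orbits over an infinite extension}\label{sec:orbits}

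\subsection{Orbits}
Let $\mu\subset\Qbar^\times$ be the group of roots of unity, and write $\Gamma_F=\Gal(\Qbar/F)$ for a subfield $F$ of $\Qbar$. Throughout, $K$ is a number field, $L/K$ is a Galois extension containing $\mu$, and $G=\Gal(L/K)$.

By an \emph{orbit} we mean a $\Gamma_L$-orbit in $\Qbar^\times\setminus\mu$. The orbit $Z$ of $\alpha$ has $[L(\alpha):L]$ elements, all of the same height $h(Z)>0$. The group $G$ acts on the finite $\Gamma_L$-stable subsets of $\Qbar^\times$, with open stabilizers. Since $\mu\subset L$, the set $\zeta Z$ is an orbit for every $\zeta\in\mu$.

For a finite set $X\subset \Qbar^\times$ we put $X^n=\{x^n:x\in X\}$. We call $X$ \emph{reduced} if no quotient of two distinct elements of $X$ lies in $\mu$. In that case $X^n$ is reduced and has the same cardinality as $X$, for all $n\geq1$.

\begin{lem}\label{lem:reduced}
Let $Z$ be an orbit and let $w$ be the order of the group $\{\zeta\in\mu:\zeta Z=Z\}$. Then $Z^w$ is a reduced orbit with $|Z|/w$ elements.
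\end{lem}
\begin{proof}
The group in question is $\mu_w$, and it acts freely on $Z$. If $x,y\in Z$ and $\zeta=x/y\in\mu$, then the orbits $Z$ and $\zeta Z$ meet, so $\zeta\in\mu_w$. Both assertions follow.
\end{proof}

\subsection{Admissible primes}
Let $\gerp$ be a prime of $K$ above $p$. Fix an embedding $\Qbar\subset\Qbar_p$ that induces $\gerp$, and let $v$ be the valuation with $v(p)=1$. Let $I\subset\Delta\subset G$ be the corresponding inertia and decomposition groups.

\begin{dfn}
The prime $\gerp$ is \emph{admissible} for $L/K$ if the following hold.
\begin{enumerate}
\item[(A1)] The closed normal subgroup of $G$ generated by $I$ is a $p$-adic Lie group.
\item[(A2)] There is $\varphi\in\Delta$, central in $G$, that acts on the residue field of $L$ by $x\mapsto x^q$, where $q>1$ is a power of $p$.
\item[(A3)] There is $\sigma\in I$, central in $G$, that acts on $\mu_{p^\infty}$ by $\zeta\mapsto\zeta^g$, where $g\geq2$ is an integer.
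\end{enumerate}
\end{dfn}

We recall some facts from \cite[Chapters 4, 8 and 9]{DDMS}. A compact $p$-adic Lie group has an open characteristic subgroup that is a uniform pro-$p$ group. A uniform group $N$ of dimension $m$ has a Lie lattice $\gern\cong\ZZ_p^m$, with a bijection $\exp\colon\gern\to N$. The sets $N_n=\exp(p^n\gern)$ are characteristic subgroups of index $p^{mn}$, and they form a basis of neighbourhoods of $1$. For $n\geq 2r$, the Campbell--Hausdorff formula gives an isomorphism of groups
\begin{equation}\label{eq:abelian}
\gern/p^r\gern\longrightarrow N_{n-r}/N_n,\qquad y\longmapsto\exp(p^{n-r}y).
\end{equation}

\begin{lem}\label{lem:N}
Suppose that $\gerp$ is admissible. There is a closed normal subgroup $N$ of $G$, which is a uniform pro-$p$ group, such that:
\begin{enumerate}
\item $I\cap N$ is open in $I$;
\item the conjugates of $\Lie I$ under $G$ span $\gern\otimes\QQ_p$;
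\item $N$ fixes the roots of unity of order prime to $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N^+$ be the group in (A1), and let $\exp(\gern^+)$ be an open characteristic uniform subgroup of it. The group $G$ acts continuously on $\gern^+$ by conjugation. The span $\gera\subset\gern^+\otimes\QQ_p$ of the conjugates of $\Lie I$ is $G$-stable, hence an ideal. As $\gera\cap\gern^+$ is saturated in $\gern^+$, the set $N=\exp(\gera\cap\gern^+)$ is a closed uniform subgroup \cite[Proposition 4.31]{DDMS}. It is normal in $G$ and its Lie algebra is $\gera\supset\Lie I$, which gives (1) and (2). Property (3) holds for $I$, hence for $N^+$.
\end{proof}

For an admissible prime we fix $\varphi,q,\sigma,g$ and $N$ once and for all, and we put $m=\dim N$. The group $I$ is infinite because $\mu\subset L$, so $m\geq1$. All constants below depend only on $L/K$, on $\gerp$ and on these choices. The letter $C$ denotes such a constant, and its value may change from line to line.

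\subsection{Twisting by roots of unity}
Suppose that $\gerp$ is admissible. We call an orbit $Z$ \emph{untwisted} if it is reduced and if an equality $\tau Z=\zeta Z$, with $\tau\in N$ and $\zeta\in\mu$, forces $\zeta=1$.

\begin{lem}\label{lem:twist}
Let $Z$ be a reduced orbit.
\begin{enumerate}
\item If $\tau Z=\zeta Z$, with $\tau\in N$ and $\zeta\in\mu$ of order prime to $p$, then $\zeta=1$.
\item If $Z$ is untwisted, then the finite set $NZ=\bigcup_{\tau\in N}\tau Z$ is reduced.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), $\tau$ fixes $\zeta$, so $\tau^{p^i}Z=\zeta^{p^i}Z$. The left side equals $Z$ for large $i$, because $N$ is a pro-$p$ group. As $Z$ is reduced, $\zeta^{p^i}=1$, and so $\zeta=1$.

For (2), let $x\in\tau Z$ and $y\in\tau'Z$ satisfy $x=\zeta y$ with $\zeta\in\mu$. The orbits $\tau Z$ and $\zeta\tau'Z$ meet, so they are equal. Applying $\tau'^{-1}$ gives $\tau'^{-1}(\zeta)=1$, whence $x=y$.
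\end{proof}

\section{Galois representations with a supersingular prime}\label{sec:ss}

\noindent Let $V=(V_\ell)_\ell$ be a family consisting, for each prime $\ell$, of a continuous representation of $\Gamma_K$ on a finite-dimensional $\QQ_\ell$-vector space. Let $K^{\ab}(V)$ be the compositum of $K^{\ab}$ with the fields cut out by all the $V_\ell$. Let $\gerp$ be a prime of $K$ of norm $p^f$. We say that $\gerp$ is \emph{supersingular} for $V$ if there are integers $s\geq1$ and $a$ such that:
\begin{itemize}
\item for $\ell\neq p$, the representation $V_\ell$ is unramified at $\gerp$, and the $s$-th power of Frobenius acts on it as a scalar;
\item $V_p$ is crystalline at $\gerp$, and $\Phi=p^a$ on $\Dcris(V_p)$.
\end{itemize}
Here $\Phi$ denotes the $fs$-th power of the crystalline Frobenius, which is a linear operator. The aim of this section is to show that such a prime is admissible.

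\subsection{The local image}
Put $W=V_p\oplus\QQ_p(1)$, and let $I_W\subset\Delta_W$ be the images of $I$ and $\Delta$ in $\GL(V_p)\times\QQ_p^\times$. On $\Dcris(\QQ_p(1))$ we have $\Phi=p^{-fs}$. Let $\nu\colon\Gm\to\GL(V_p)\times\Gm$ be the central cocharacter $\nu(t)=(t^a,t^{-fs})$.

\begin{lem}\label{lem:local}
Suppose that $\gerp$ is supersingular for $V$. Then $I_W$ is open in $\Delta_W$, and it contains $\nu(t)$ for all $t$ in an open subgroup of $\ZZ_p^\times$.
\end{lem}
\begin{proof}
Let $H_I\subset H$ be the Zariski closures of $I_W\subset\Delta_W$. The group $H_I$ is normal in $H$. Since $W$ is Hodge--Tate, a theorem of Sen says that $I_W$ is open in $H_I(\QQ_p)$; see \cite{Sen73} and \cite[Th\'eor\`eme 1]{SerreHT}. It is therefore enough to prove that $H/H_I$ is finite and that $\nu$ factors through $H$.

By a tensor space we mean a finite direct sum of spaces $V_p^{\otimes i}\otimes (V_p^\vee)^{\otimes j}\otimes\QQ_p(k)$. A tensor space is crystalline, and it decomposes as $T=\bigoplus_{w\in\ZZ}T_w$, where $\nu(t)$ acts on $T_w$ by $t^w$ and $\Phi$ acts on $\Dcris(T_w)$ by $p^w$.

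Let $U$ be a faithful representation of $H/H_I$. As a representation of $H$ it is a subquotient of a tensor space. Hence $\Phi$ is diagonalizable on $\Dcris(U)$, with eigenvalues in $p^\ZZ$. On the other hand $U$ is unramified, so after extension of scalars $\Phi$ is identified with the $s$-th power of the geometric Frobenius acting on $U$. The eigenvalues of the latter are $p$-adic units. Thus the $s$-th power of Frobenius is the identity on $U$. The Zariski dense image of $\Delta_W$ in $H/H_I$ is then finite, and so is $H/H_I$.

By Chevalley's theorem, $H$ is the stabilizer in $\GL(V_p)\times\Gm$ of a line $U'$ in some tensor space $T$. The line $\Dcris(U')$ is stable under $\Phi$, so it lies in a single $\Dcris(T_w)$. Hence $U'\subset T_w$, and $\nu$ stabilizes $U'$.
\end{proof}

\subsection{Admissibility}

\begin{prop}\label{prop:admissible}
A prime that is supersingular for $V$ is admissible for $K^{\ab}(V)/K$.
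\end{prop}
\begin{proof}
The group $G$ embeds in $\Gal(K^{\ab}/K)\times\prod_\ell\GL(V_\ell)$. In particular, an element that acts as a scalar on each $V_\ell$ is central.

The closed normal subgroup generated by $I$ acts trivially on $V_\ell$ for $\ell\neq p$. Its image in $\Gal(K^{\ab}/K)$ is the inertia group at $\gerp$, which by class field theory is a quotient of the unit group of $K_\gerp$. It is therefore a closed subgroup of a $p$-adic Lie group, and (A1) follows.

Let $\varphi_0\in\Delta$ be a Frobenius element. By Lemma~\ref{lem:local} there are a positive multiple $j$ of $s$ and an element $\tau\in I$ such that $\varphi_0^j$ and $\tau$ act in the same way on $W$. Then $\varphi=\varphi_0^j\tau^{-1}$ is trivial on $V_p$ and scalar on the other $V_\ell$. This gives (A2), with $q=p^{fj}$.

Finally, let $u>1$ be an integer that is $p$-adically close to $1$, and choose $\sigma\in I$ acting on $W$ as $\nu(u^{-1})$. It is scalar on $V_p$ and trivial on the other $V_\ell$. This gives (A3), with $g=u^{fs}$.
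\end{proof}

\subsection{Examples}

\subsubsection{}\label{ex:abelian}
Let $A/K$ be an abelian variety with good supersingular reduction at $\gerp$, and let $V_\ell$ be its rational Tate modules. A power of the Frobenius endomorphism of the reduction is multiplication by a power of $p$. The representation $V_p$ is crystalline, and $\Dcris(V_p)$ is dual to the first crystalline cohomology of the reduction \cite{Fontaine}. Hence $\gerp$ is supersingular for $V$, and it is admissible for $K^{\ab}(A_\tors)/K$.

\subsubsection{}\label{ex:modular}
Consider a newform $\sum a_nq^n$ of weight $k\geq2$ and character $\chi$, and let $V_\ell$ be the sum of its $\lambda$-adic representations over $\lambda\mid\ell$. Suppose that $p$ does not divide the level and that $a_p=0$. With the cohomological normalization, the geometric Frobenius satisfies $X^2+\chi(p)p^{k-1}=0$ on $V_\ell$ for $\ell\neq p$. The representation $V_p$ is crystalline, and the crystalline Frobenius satisfies the same equation \cite{Scholl,Saito}. As $-\chi(p)$ is a root of unity, $p$ is supersingular for $V$.

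\subsubsection{}
Condition (A3) cannot be dispensed with in what follows. Let $p$ be odd, $K=\QQ$ and $L=\QQ(\mu,p^{1/p^\infty})$. The field $\QQ(\mu_{p^\infty},p^{1/p^\infty})$ is a $p$-adic Lie extension that is totally ramified at $p$, so (A1) and (A2) hold. Yet $L$ contains numbers of arbitrarily small positive height.

\section{Two lemmas on congruences between finite sets}\label{sec:cong}

\noindent For a polynomial $f\in\Qbar_p[t]$, let $v(f)$ be the least valuation of its coefficients. An \emph{equation} of a finite set $X\subset\Qbar^\times$ is a polynomial $f=c\prod_{x\in X}(t-x)$ with $v(f)=0$. Let $X$ and $X'$ have the same cardinality and let $a>0$ be a real number. We write
\[ X\equiv_a X' \]
if $X$ and $X'$ have equations $f$ and $f'$ with $v(f-f')\geq a$. Two equations of the same set differ by a unit, so this is an equivalence relation. It does not assert that individual points of $X$ are close to points of $X'$. For this reason we shall need no information on the ramification of the points themselves.

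A set that is stable under $\Gamma_F$ has an equation with coefficients in $F$: divide its monic polynomial by a coefficient of least valuation.

\subsection{Raising to the $p$-th power}
For a power $q$ of $p$, let $f^{(q)}$ be the polynomial obtained by raising each coefficient of $f$ to the $q$-th power. The next lemma is a version for $\Gm$, with ramified coefficients allowed, of the congruence used in \cite{Mello}.

\begin{lem}\label{lem:power}
Let $X$ and $X'$ be reduced sets of the same cardinality.
\begin{enumerate}
\item If $f$ is an equation of $X$, then $X^q$ has an equation $F$ with $v(F-f^{(q)})\geq 1/(p-1)$.
\item If $X\equiv_aX'$, then $X^p\equiv_{\min(pa,\,a+1)}X'^{\,p}$.
\item If $X\equiv_a X'$ and $a\geq p^{-j}$, then $X^{p^{j+i}}\equiv_{i+1}X'^{\,p^{j+i}}$. Here $i,j\geq0$ are integers.
\end{enumerate}
\end{lem}
\begin{proof}
Define $f^{[p]}$ by $f^{[p]}(t^p)=\prod_{\zeta\in\mu_p}f(\zeta t)$. By Gauss's lemma it is an equation of $X^p$. Modulo $1-\zeta_p$, the product is congruent to $f(t)^p$, hence to $f^{(p)}(t^p)$. This proves (1) for $q=p$, and the general case follows by induction.

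For (2), take an equation $f'=f+u$ of $X'$ with $v(u)\geq a$. Then
\[ f'^{[p]}(t^p)=\sum_{S\subseteq\mu_p}P_S(t),\qquad P_S(t)=\prod_{\zeta\in S}u(\zeta t)\prod_{\zeta\notin S}f(\zeta t). \]
The empty set contributes $f^{[p]}(t^p)$, and $S=\mu_p$ contributes a term of valuation at least $pa$. The group $\mu_p$ permutes the remaining subsets freely, and $P_{\xi S}(t)=P_S(\xi t)$. The sum $\sum_{\xi\in\mu_p}P_S(\xi t)$ is $p$ times the sum of those monomials of $P_S$ whose degree is divisible by $p$. Its valuation is at least $a+1$, and (2) follows.

For (3), we may assume that $a=p^{-j}$. Then $j$ applications of (2) bring the exponent to $1$, and each further application adds $1$.
\end{proof}

\subsection{The total depth of congruences}
Replacing $X$ by $\gamma X$, for $\gamma\in\Gamma_K$, amounts to changing the place above $\gerp$. We give $\Gamma_K$ the Haar measure of total mass $1$, and we put
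\[ \kappa=\frac{\log p}{[K:\QQ]}. \]
The archimedean part of the following argument is Mahler's bound for the discriminant \cite{Mahler}.

\begin{lem}\label{lem:energy}
Let $X_1,\dots,X_M$ be pairwise disjoint subsets of $\Qbar^\times$, each consisting of $D$ numbers of height at most $\eta$. Let $U\subset\Gamma_K$ be an open set of measure at least $\vartheta$. Suppose that for every $\gamma\in U$ and every $i$ there are at least $B$ indices $j\neq i$ with $\gamma X_i\equiv_a\gamma X_j$. Then
\[ \kappa\,\vartheta\, a\,B\leq\log(MD)+2MD\eta. \]
\end{lem}
\begin{proof}
Let $X=\bigcup X_i$ and $n=MD$, and let $F$ be a finite Galois extension of $K$ containing $X$. For a place $w$ of $F$, let $|\cdot|_w$ extend the usual absolute value on $\QQ$, let $d_w=[F_w:\QQ_w]/[F:\QQ]$, and put
\[ \mathcal E_w=\sum_{\substack{x,y\in X\\ x\neq y}}\log\frac{\max(1,|x|_w)\max(1,|y|_w)}{|x-y|_w}, \]
a sum over ordered pairs. The product formula gives
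\begin{equation}\label{eq:product}
\sum_wd_w\mathcal E_w=2(n-1)\sum_{x\in X}h(x)\leq2n^2\eta.
\end{equation}
If $w$ is archimedean, Hadamard's inequality for the Vandermonde determinant of $X$ shows that $\mathcal E_w\geq-n\log n$. If $w$ is finite, every term of $\mathcal E_w$ is non-negative.

Now let $w$ be given by $|x|_w=p^{-v(\gamma x)}$, with $\gamma\in U$. Let $f$ and $f'$ be equations of $\gamma X_i$ and $\gamma X_j$, where $i\neq j$. By Gauss's lemma, the pairs in $X_i\times X_j$ contribute exactly $v(\Res(f,f'))\log p$ to $\mathcal E_w$. In Sylvester's determinant we may replace the $D$ rows formed from $f'$ by the corresponding rows formed from $f'-f$. So if $v(f-f')\geq a$, then $v(\Res(f,f'))\geq aD$. It follows that $\mathcal E_w\geq MB\cdot aD\log p$.

The places of $F$ above $\gerp$ are permuted transitively by $\Gamma_K$, and their total weight is at least $1/[K:\QQ]$. Those that come from $U$ therefore have total weight at least $\vartheta/[K:\QQ]$. Thus the left side of \eqref{eq:product} is at least $n\kappa\vartheta aB-n\log n$, and we divide by $n$.
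\end{proof}

\section{A problem in ramification theory}\label{sec:ram}

\noindent In this section $\gerp$ is admissible for $L/K$. The \emph{level} of an orbit $Z$ is the least $n\geq0$ such that $N_n$ stabilizes $Z$. Our goal is the following bound.

\subsection{Untwisted orbits}

\begin{prop}\label{prop:untwisted}
If $Z$ is an untwisted orbit with $D$ elements, then
\[ h(Z)\geq D^{-1}\exp(-C\sqrt{\log 2D}). \]
\end{prop}

When the level is high, we shall apply Lemma~\ref{lem:energy} to the translates of $Z$ by inertia. We need to know that these translates are close to one another, and that there are many of them. We settle these two points first, and prove the proposition in \S\ref{subsec:proof}.

\subsection{How far inertia moves an integer}
Let $F$ be the completion of the maximal unramified extension of $K_\gerp$, and let $e$ be its absolute ramification index. The extension $LF/F$ is totally ramified, and its Galois group is the $p$-adic Lie group $I$. Put $I_n=I\cap N_n$. For large $n$ we have $I_n=\exp(p^n(\gern\cap\Lie I))$, so the $I_n$ form a Lie filtration of $I$. Let $I^u$ be the ramification groups in the upper numbering. Sen's theorem \cite{Sen72} provides an integer $c_0\geq1$ such that
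\begin{equation}\label{eq:sen}
I^{e(n+c_0)}\subset I_n\subset I^{e(n-c_0)}\qquad\text{for all }n\geq c_0.
\end{equation}
Put $c_1=3c_0+1$.

\begin{lem}\label{lem:close}
Let $r\geq1$ and $n\geq r+c_1$. If $\iota\in I_{n-r}$ and $x\in L^{N_n}$ satisfies $v(x)\geq0$, then
\[ v(\iota x-x)\geq p^{-m(r+c_1)}. \]
\end{lem}
\begin{proof}
Put $u=e(n-r-c_0)$ and $n'=n-r-2c_0-1\geq c_0$. By \eqref{eq:sen} we have $\iota\in I^u$, and $I^w\subset I_{n'}$ for all $w\geq u-e$.

The element $x$ lies in the finite extension of $F$ with group $I/I_n$, whose absolute ramification index is $e[I:I_n]$. By Herbrand's theorem \cite[Chapter IV, \S3]{SerreCL}, the image of $\iota$ in $I/I_n$ belongs to the ramification group whose index in the lower numbering is
\[ \psi(u)=\int_0^u[I:I^wI_n]\,dw\geq e\,[I:I_{n'}]. \]
Therefore
\[ v(\iota x-x)\geq\frac{\psi(u)}{e\,[I:I_n]}\geq\frac1{[I_{n'}:I_n]}\geq p^{-m(n-n')}, \]
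and $n-n'\leq r+c_1$.
\end{proof}

\subsection{The size of the inertia orbits}
By Lemma~\ref{lem:N} we can choose $y_1,\dots,y_m\in\gern$ with $\exp(y_i)\in I$, elements $\gamma_1,\dots,\gamma_m\in\Gamma_K$, and an integer $c_2\geq0$, such that the $\ZZ_p$-span of the vectors $\Ad(\gamma_i^{-1})y_i$ contains $p^{c_2}\gern$. Put
\[ \vartheta=|\GL_m(\ZZ/p^{c_2+1}\ZZ)|^{-1}. \]
The point of the next lemma is that $\vartheta$ depends neither on $r$ nor on $n$.

\begin{lem}\label{lem:many}
Let $r>c_2$ and $n\geq2r$. Let $H$ be a subgroup of $N_{n-r}$ that contains $N_n$ but not $N_{n-1}$, and let $Q$ be the abelian group $N_{n-r}/H$. There is an open set $U\subset\Gamma_K$ of measure at least $\vartheta$ such that, for every $\gamma\in U$, the image of $\gamma^{-1}I_{n-r}\gamma$ in $Q$ has order at least $p^{r-c_2}$.
\end{lem}
\begin{proof}
By \eqref{eq:abelian}, $Q$ is a quotient of $\gern/p^r\gern$. It is not killed by $p^{r-1}$, since $H\not\supset N_{n-1}$. Hence there is a surjective homomorphism $\lambda\colon\gern\to\ZZ/p^r\ZZ$ that factors through $Q$. As $r>c_2$, there is an index $i$ with
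\[ \lambda(\Ad(\gamma_i^{-1})y_i)\not\equiv0\pmod{p^{c_2+1}}. \]
Let $U$ be the set of $\gamma\in\Gamma_K$ that act on $\gern/p^{c_2+1}\gern$ as $\gamma_i$ does. It is a coset of an open subgroup of index at most $\vartheta^{-1}$. For $\gamma\in U$, the element $\lambda(\Ad(\gamma^{-1})y_i)$ is again non-zero modulo $p^{c_2+1}$. So the image of $\gamma^{-1}\exp(p^{n-r}y_i)\gamma$ in $Q$ has order at least $p^{r-c_2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:untwisted}}\label{subsec:proof}
Let $r$ be the least integer such that $r\geq\max(c_1,c_2+1)$ and
\begin{equation}\label{eq:r}
\kappa\vartheta\,(p^{r-c_2}-1)\geq\log(p^{mr}D)+1.
\end{equation}
Then $p^r\leq C\log2D$. Let $n$ be the level of $Z$. By Lemma~\ref{lem:twist}, the set $NZ$ is reduced.

\subsubsection{High level}
Suppose that $n\geq2r$. Let $H$ be the stabilizer of $Z$ in $N_{n-r}$, and let $Q$ and $U$ be as in Lemma~\ref{lem:many}. Put $b=m(r+c_1)$ and
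\[ X_\tau=(\tau Z)^{p^b},\qquad \tau\in Q. \]
There are $|Q|\leq p^{mr}$ of these sets. Since $NZ$ is reduced, they are pairwise disjoint and each has $D$ elements. The elements have height $p^bh(Z)$.

Let $\gamma\in U$, $\tau\in Q$ and $\iota\in I_{n-r}$. Because $N_n$ is normal in $G$, it stabilizes the orbit $\gamma\tau Z$, which therefore has an equation $f$ with coefficients in $L^{N_n}$. The polynomial $\iota f$ is an equation of $\iota\gamma\tau Z=\gamma\tau'Z$, where $\tau'=(\gamma^{-1}\iota\gamma)\tau\in Q$. As $n\geq r+c_1$, Lemma~\ref{lem:close} gives $v(\iota f-f)\geq p^{-b}$. By Lemma~\ref{lem:power}(3),
\[ \gamma X_\tau\equiv_1\gamma X_{\tau'}. \]
When $\iota$ varies, $\tau'$ takes at least $p^{r-c_2}$ values. We may thus apply Lemma~\ref{lem:energy} with $a=1$ and $B=p^{r-c_2}-1$. In view of \eqref{eq:r}, it yields $2p^{mr+b}D\,h(Z)\geq1$. Hence
\[ h(Z)\geq\frac{1}{C\,D\,(\log2D)^{2m}}, \]
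which is stronger than required.

\subsubsection{Low level}
Suppose that $n<2r$. Let $Y=NZ$ and $D'=|Y|$. Then
\begin{equation}\label{eq:Dprime}
D'\leq p^{2mr}D\leq C\,D\,(\log2D)^{2m}.
\end{equation}
Since $I\cap N$ is open in $I$, the value group of $v$ on $L^N$ is $\frac1{e'}\ZZ$ for some integer $e'\geq1$. By (A2) we have $v(\varphi x-x^q)\geq1/e'$ for all $x\in L^N$ with $v(x)\geq0$. Fix an integer $j$ with $p^j\geq\max(e',p-1)$.

Let $\gamma\in G$. The reduced set $\gamma Y$ is stable under $N$, so it has an equation $f$ with coefficients in $L^N$. Then $\varphi f$ is an equation of $\varphi\gamma Y$, and $v(\varphi f-f^{(q)})\geq p^{-j}$. Using Lemma~\ref{lem:power}(1) and the fact that $\varphi$ is central, we obtain
\begin{equation}\label{eq:frob}
\gamma Y^q\equiv_{p^{-j}}\gamma\varphi Y\qquad\text{for all }\gamma\in G.
\end{equation}

Let $k$ be the least positive integer such that
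\begin{equation}\label{eq:k}
\kappa k^2\geq\log((k+1)D')+1.
\end{equation}
By \eqref{eq:Dprime} we have $k\leq C\sqrt{\log2D}$. Consider the sets
\[ X_i=\varphi^{-i}\,Y^{q^ip^{j+k}},\qquad 0\leq i\leq k. \]
Each has $D'$ elements. They are pairwise disjoint, because all elements of $X_i$ have height $q^ip^{j+k}h(Z)$.

In \eqref{eq:frob}, replace $\gamma$ by $\gamma\varphi^{-i-1}$ and raise both sets to the power $q^ip^{j+k}$. Lemma~\ref{lem:power}(3) gives $\gamma X_{i+1}\equiv_k\gamma X_i$. By transitivity, any two of the sets $\gamma X_i$ satisfy this congruence. We apply Lemma~\ref{lem:energy} with $U=\Gamma_K$, $M=k+1$ and $a=B=k$. In view of \eqref{eq:k}, it yields
\[ 2(k+1)\,D'\,q^kp^{j+k}\,h(Z)\geq1. \]
The bounds on $k$ and $D'$ now give the proposition. \qed

\section{The main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $K$ be a number field and let $L/K$ be a Galois extension containing all roots of unity. Suppose that some prime of $K$ above $p$ is admissible for $L/K$. There is a constant $C$ such that every $\alpha\in\Qbar^\times\setminus\mu$ satisfies
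\[ h(\alpha)\geq\frac{\exp(-C\sqrt{\log2D})}{D\cdot D_p},\qquad D=[L(\alpha):L]. \]
If $\alpha^{-1}$ is conjugate to $\alpha$ over $L$, the factor $D_p$ may be omitted.
\end{thm}
\begin{proof}
Let $Z$ be the orbit of $\alpha$. We reach Proposition~\ref{prop:untwisted} in four steps.

\medskip

\noindent{\bf Step 1: Elements of $L$.}
Suppose that $\alpha\in L$. Following \cite{Hab}, put $\beta=\sigma(\alpha)/\alpha^g$. Then
\[ 0<(g-1)h(\alpha)\leq h(\beta)\leq(g+1)h(\alpha). \]
We claim that the orbit $\{\beta\}$ is untwisted. Suppose that $\tau\beta=\zeta\beta$, with $\tau\in N$ and $\zeta\in\mu$, and let $x=\tau(\alpha)/\alpha$. Since $\sigma$ is central, $\sigma(x)/x^g=\zeta$. Hence $h(x)=g\,h(x)$, and so $x\in\mu$. By (A3), the order of $\zeta=\sigma(x)/x^g$ is then prime to $p$. Lemma~\ref{lem:twist}(1) shows that $\zeta=1$, as claimed.

Proposition~\ref{prop:untwisted}, with $D=1$, now gives a constant $c_3>0$ such that
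\begin{equation}\label{eq:B}
h(\alpha)\geq c_3\qquad\text{for all }\alpha\in L^\times\setminus\mu.
\end{equation}

\medskip

\noindent{\bf Step 2: Passing to a reduced orbit.}
Let $w$ be as in Lemma~\ref{lem:reduced}. Replacing $\alpha$ by $\alpha^w$ multiplies the height by $w$ and divides $D$ by $w$. So $D\,h(\alpha)$ is unchanged, while $D$ and $D_p$ do not increase. If $Z$ is stable under inversion, so is $Z^w$. We may therefore assume that $Z$ is reduced.

\medskip

\noindent{\bf Step 3: The reciprocal case.}
Suppose that $Z$ is stable under inversion. We claim that $Z^2$ is untwisted. Let $\tau Z^2=\zeta Z^2$, with $\tau\in N$ and $\zeta\in\mu$. Choose $x\in\tau Z$ and $y\in Z$ with $x^2=\zeta y^2$, and put $\xi=x/y\in\mu$. Then $\tau Z=\xi Z$. This set is also stable under inversion, so $\xi Z=\xi^{-1}Z$. As $Z$ is reduced, $\zeta=\xi^2=1$. Proposition~\ref{prop:untwisted}, applied to $Z^2$, gives the last assertion of the theorem.

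\medskip

\noindent{\bf Step 4: The general case.}
Let $z=\prod_{x\in Z}x\in L^\times$. If $z\notin\mu$, then $D\,h(\alpha)\geq h(z)\geq c_3$ by \eqref{eq:B}, and we are done. Otherwise we divide $\alpha$ by a $D$-th root of $z$. This changes neither $D$ nor $h(\alpha)$, and the orbit stays reduced. So we may assume that $z=1$.

We claim that $Z^{D_p}$ is untwisted. Let $\tau Z^{D_p}=\zeta Z^{D_p}$, with $\tau\in N$ and $\zeta\in\mu$. As in Step 3, there is $\xi\in\mu$ with $\tau Z=\xi Z$ and $\xi^{D_p}=\zeta$. Taking the product of the elements on each side of $\tau Z=\xi Z$, we find that $\xi^D=1$. The order of $\zeta$ therefore divides $D/D_p$, which is prime to $p$. By Lemma~\ref{lem:twist}(1), $\zeta=1$.

The orbit $Z^{D_p}$ has $D$ elements, of height $D_p\,h(\alpha)$. Proposition~\ref{prop:untwisted} completes the proof.
\end{proof}

\subsection{Torsion fields and modular forms}
We now combine Theorem~\ref{thm:main} with the results of \S\ref{sec:ss}.

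\begin{thm}\label{thm:torsion}
Let $A$ be an abelian variety over a number field $K$ and let $L=K^{\ab}(A_\tors)$. Let $\alpha\in\Qbar^\times\setminus\mu$ and put $D=[L(\alpha):L]$.
\begin{enumerate}
\item If $A$ is an elliptic curve and $K$ has a real place, then for every $\varepsilon>0$
\[ h(\alpha)\geq c\,D^{-1-\varepsilon},\qquad c=c(A,K,\varepsilon)>0. \]
The same holds for every $A$ with infinitely many primes of supersingular reduction.
\item If $A$ has potentially supersingular reduction at one prime above $p$, then
\[ h(\alpha)\geq \frac{\exp(-C\sqrt{\log 2D})}{D\cdot D_p},\qquad C=C(A,K,p). \]
The factor $D_p$ may be omitted if $\alpha^{-1}$ is conjugate to $\alpha$ over $L$.
\end{enumerate}
\end{thm}
\begin{proof}
We begin with (2). Choose a finite Galois extension $K'/K$ inside $L$ over which $A$ has good reduction above the given prime; the field $K(A[15])$ will do. By \S\ref{ex:abelian} and Proposition~\ref{prop:admissible}, a prime of $K'$ above $p$ is admissible for $K'^{\ab}(A_\tors)/K'$. Conditions (A1)--(A3) pass to any Galois subextension that contains $\mu$. So this prime is admissible for $L/K'$, and Theorem~\ref{thm:main} applies.

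For (1), recall that an elliptic curve over a number field with a real place has infinitely many primes of supersingular reduction, by Elkies \cite{Elk87,Elk89}. Fix an integer $k\geq2/\varepsilon$, and choose $k$ supersingular primes with distinct residue characteristics $p_1,\dots,p_k$. The product $D_{p_1}\cdots D_{p_k}$ divides $D$, so $D_{p_i}\leq D^{1/k}\leq D^{\varepsilon/2}$ for some $i$. We apply (2) at that prime, with the largest of the $k$ constants.
\end{proof}

Part (1) can be read as a statement about the Mahler measure $M(\alpha)$. A number of small measure generates a field that is almost disjoint from every given torsion field.

\begin{cor}
Let $E$ be an elliptic curve over $\QQ$ and let $\varepsilon>0$. There is a constant $C=C(E,\varepsilon)$ such that every $\alpha\in\Qbar^\times\setminus\mu$ of degree $d$ over $\QQ$ satisfies
\[ [\QQ(\alpha)\cap\QQ(E_\tors):\QQ]\leq C\,d^{\varepsilon}\log M(\alpha). \]
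\end{cor}
\begin{proof}
The field $L=\QQ(E_\tors)$ is Galois over $\QQ$ and contains $\QQ^{\ab}$. The left side equals $d/D$, where $D=[L(\alpha):L]\leq d$. By Theorem~\ref{thm:torsion}(1), $\log M(\alpha)=d\,h(\alpha)\geq c\,(d/D)\,d^{-\varepsilon}$.
\end{proof}

\begin{cor}\label{cor:modular}
Consider a newform of weight at least $2$, with arbitrary level, character and coefficient field. Suppose that $a_p=0$ for some prime $p$ not dividing the level. Let $L$ be the compositum of $\QQ^{\ab}$ with the fields cut out by all its $\lambda$-adic representations. Then the conclusions of Theorem~\ref{thm:main} hold for $L$. In particular, for every $\varepsilon>0$ there is $c>0$ such that
\[ h(\alpha)\geq c\,[L(\alpha):L]^{-2-\varepsilon}\qquad\text{for all }\alpha\in\Qbar^\times\setminus\mu, \]
and every finite extension of $L$ has property {\rm (B)}.
\end{cor}
\begin{proof}
By \S\ref{ex:modular} and Proposition~\ref{prop:admissible}, the prime $p$ is admissible for $L/\QQ$. The remaining assertions follow from $D_p\leq D$.
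\end{proof}

\end{document}
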